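\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{q}{Question}
\renewcommand{\themainthm}{\Alph{mainthm}}
\renewcommand{\refname}{Bibliography}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\O}{\mathcal O}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ol}{\overline}
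\newcommand{\wt}{\widetilde}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title[Serre's problem for nilpotent groups]{Serre's problem for two-step nilpotent groups and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every polynomial $p$ with integer coefficients we attach an explicit torsion-free $2$-step nilpotent group $\Gamma_p$. If $p$ has a rational zero, then $\Gamma_p$ is the fundamental group of a smooth complex affine surface. If it has none, then no normal quasi-projective variety has a fundamental group with the rational Malcev completion of $\Gamma_p$. Together with the recently announced negative solution of Hilbert's tenth problem over $\Q$, this shows that no algorithm recognises the quasi-projective groups among $2$-step nilpotent groups.

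As a second application, we find two lattices in one nilpotent Lie group such that the first is quasi-projective and the second is not commensurable with any quasi-projective group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nilpotent fundamental groups}

A group is \emph{quasi-projective} if it is the fundamental group of a smooth complex quasi-projective variety. Serre's problem asks for a characterisation of these groups. The nilpotent case is the one in which an answer looks most accessible. A finitely generated nilpotent group is determined up to commensurability by a rational Lie algebra, and the isomorphism problem for such groups is decidable \cite{GS}. If the group comes from a variety, its Lie algebra carries a mixed Hodge structure \cite{Morg}, and the variety maps to the associated higher Albanese manifolds \cite{HZ}. Moreover, polycyclic quasi-projective groups are virtually nilpotent \cite{AN}.

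Non-abelian projective examples were found in \cite{SVdV, Camp}, and restrictions were derived from Hodge theory in \cite{Camp, CT, AC, Shi25, Shi26}. Much of the later work concerns Campana's question whether a nilpotent fundamental group has to be virtually $2$-step nilpotent. Rogov proved this for varieties whose third Albanese map is dominant \cite{Rog25} and for aspherical varieties \cite{Rog26}. Cao, Deng, Hacon and P\u{a}un proved it for special varieties \cite{CDHP}. In general it fails: Polevoy and Rogov found an affine surface with virtually $3$-step nilpotent fundamental group, and they report further examples due to Shimoji \cite{PR}.

The problem behind these works is to say \emph{which} nilpotent groups occur, and it has remained open even for $2$-step nilpotent groups. We show that already in this case it contains the problem of solving arbitrary Diophantine equations in rational numbers.

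\subsection{Main results}

\begin{mainthm}\label{main}
There is an algorithm which, given $p\in\Z[t_1,\ldots,t_r]$, produces a finite presentation of a torsion-free $2$-step nilpotent group $\Gamma_p$ such that the following are equivalent:
\begin{itemize}
\item[(i)] $p$ has a zero in $\Q^r$;
\item[(ii)] $\Gamma_p$ is the fundamental group of a smooth complex affine surface;
\item[(iii)] there is a normal complex quasi-projective variety whose fundamental group has the same rational Malcev Lie algebra as $\Gamma_p$.
\end{itemize}
\end{mainthm}

The varieties in (iii) have arbitrary dimension and need not be defined over a number field.

By the main theorem of the recent preprint \cite{OAI} (see also \cite{Sun}), no algorithm decides whether a polynomial with integer coefficients has a rational zero. We use that theorem only for the next statement.

\begin{maincor}\label{undecidable}
No algorithm decides, given a finite presentation of a torsion-free $2$-step nilpotent group, whether the group is quasi-projective. The same holds if normal varieties are allowed, or if the question is asked up to commensurability.
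\end{maincor}

Morgan's restrictions are usually applied to the real Malcev Lie algebra. Our second theorem shows that no condition on that algebra characterises quasi-projective groups.

\begin{mainthm}\label{lattices}
There is a simply connected $2$-step nilpotent Lie group containing lattices $\Gamma$ and $\Gamma'$ such that $\Gamma$ is the fundamental group of a smooth affine surface, while no group commensurable with $\Gamma'$ is the fundamental group of a normal quasi-projective variety. In particular, being virtually quasi-projective is not a quasi-isometry invariant of nilpotent groups.
\end{mainthm}

We outline the proof of Theorem \ref{main}. The equation is first rewritten as a Hermitian polynomial $F$ on a vector space $V$ over $\Q(\ii)$. We build a Lie algebra $\g_F$ generated by $V$ and by a space $B$ of linear maps from $V$ to the centre. There is a hyperplane $B_0\subset B$ with the following property: if an element of $B\setminus B_0$ commutes with $v\in V$, then $F(v)=0$.

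Suppose that $\g_F$ comes from a variety. Hodge theory forces $B$ to be spanned by meridians of boundary divisors. The meridian of a divisor commutes with the loops lying on that divisor, and the classes of these loops are \emph{rational} vectors. This produces a rational zero of $F$, and the Hodge index theorem shows that it can be taken non-trivial.

The converse is harder. A solution of the equation gives a grid of $2^n$ zeros of $F$. We construct a surface with a pencil in which two fibres consist of elliptic curves pointing in the directions of this grid. The complement of these curves and of some others has a large fundamental group. We multiply the surface by a power of an elliptic curve, remove many translates of abelian subvarieties, and then add exceptional divisors in order to impose relations. The translates are chosen at random. This provides so many relations that the resulting group is nilpotent and its Lie algebra no longer remembers the solution.

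Adding exceptional divisors to the complement of an elliptic arrangement is the method by which the example of \cite{PR} is built. Fibre products were used to construct nilpotent fundamental groups in \cite{SVdV, Camp, CT}, and fibres of maps from products of curves to an elliptic curve were studied in \cite{DPS}. Encoding Diophantine equations in nilpotent groups is a classical device in algorithmic group theory, see \cite{Rom}.

\subsection{Organisation of the paper}

Section \ref{prelim} collects the facts we need from topology and Hodge theory. In Section \ref{algebra} we define the Lie algebras $\g_F$ and encode equations in them. The obstruction is proved in Section \ref{obstruction sec}. Section \ref{surface sec} contains the construction of the surface, and Section \ref{realisation sec} contains the realisation theorem. The main results are deduced in Section \ref{proofs}. Some open questions are listed in Section \ref{conclusion}.

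\medskip
\textbf{Conventions.} Varieties are irreducible, quasi-projective and defined over $\C$. Base points are omitted. We put $K=\Q(\ii)$, $\O=\Z[\ii]$ and $E=\C/\O$. An $\O$-linear form on $\O^d$, its extension to $K^d$ and the induced homomorphism $E^d\to E$ are denoted by the same letter.

\section{Preliminaries from topology and Hodge theory}\label{prelim}

\subsection{Malcev Lie algebras}

Let $\g$ be the rational Malcev Lie algebra of $\pi_1(X)$, where $X$ is a variety. Then $\g/[\g,\g]=H_1(X,\Q)$. By a theorem of Sullivan, the kernel of the cup product $\Lambda^2H^1(X,\Q)\to H^2(X,\Q)$ is the image of the dual of the bracket
\[
\Lambda^2H_1(X,\Q)\to[\g,\g]/[\g,[\g,\g]],
\]
see \cite[Chapter 3]{ABCKT}. Note that a $2$-step nilpotent Lie algebra is determined by its abelianisation together with the kernel of this bracket.

\begin{lemma}\label{commensurable}
Let $Y$ be a smooth variety of dimension at least $2$. Suppose that $\pi_1(Y)$ is nilpotent and that its Malcev Lie algebra $\g$ is $2$-step nilpotent. Then every finitely generated torsion-free nilpotent group $\Gamma$ with Malcev Lie algebra $\g$ is the fundamental group of a smooth affine surface.
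\end{lemma}
\begin{proof}
After passing to a finite \'etale cover, $\pi_1(Y)$ is torsion-free, so both it and $\Gamma$ are lattices in $\exp\g$. Let $\delta_a$ be the automorphism of $\g$ acting by $a^2$ on $[\g,\g]$ and by $a$ on a fixed complement. If $a$ is a sufficiently divisible integer, then $\delta_a(\Gamma)$ is a subgroup of $\pi_1(Y)$, necessarily of finite index. Hence $\Gamma$ is the fundamental group of a finite \'etale cover of $Y$. This cover is homotopy equivalent to a smooth affine variety \cite{Jou}. A general two-dimensional linear section of the latter has the same fundamental group \cite[Part II, 5.1]{GM}.
\end{proof}

\subsection{Hodge theory in degree one}

Let $X$ be smooth and let $\ol X$ be a smooth projective compactification with simple normal crossing (snc) boundary. For a boundary component $D$, let $t_D\in H_1(X,\Q)$ be the class of its meridian. We use the following facts.
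\begin{itemize}
\item[(H1)] The Hodge types of $H_1(X,\Q)$ are among $(-1,0)$, $(0,-1)$, $(-1,-1)$. The subspace $W_{-2}$ is spanned by the $t_D$, and the quotient by it is $H_1(\ol X,\Q)$. For every $\alpha\in H^1(X,\Q)$ one has $\sum_D\alpha(t_D)[D]=0$ in $H^2(\ol X,\Q)$ \cite{Del}.
\item[(H2)] If $\alpha,\beta\in F^1H^1(X,\C)$ are linearly independent and $\alpha\cup\beta=0$, then both are pulled back along a dominant morphism to a smooth curve of negative Euler characteristic.
\end{itemize}
Indeed, in (H2) the classes are logarithmic $1$-forms, and their wedge product vanishes as a form by \cite{Del}. So (H2) is the logarithmic Castelnuovo--de Franchis theorem \cite{Bau, Cat}.

\subsection{Removing fibres of a pencil}

Let $C$ be $E$ or $\C^\times$. Let $p\colon\ol W\to C$ be a surjective projective morphism with connected fibres, where $\ol W$ is smooth of dimension at least $2$. Let $D\subset\ol W$ be a reduced divisor and put $W=\ol W\setminus D$. Call $c\in C$ \emph{good} if $p$ and $p|_D$ are smooth at all points of $p^{-1}(c)$ outside a subset of codimension at least $2$ in $p^{-1}(c)$. All but finitely many points are good.

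The next lemma is a variant of results in \cite{Nori, Shim, PR}.

\begin{lemma}\label{pencil}
Assume that every fibre of $W\to C$ contains a point at which $p$ is smooth.
\begin{itemize}
\item[(i)] If $\Sigma\subset C$ is a finite set of good points, then
\[
\pi_1(W\setminus p^{-1}(\Sigma))\xrightarrow{\ \sim\ }\pi_1(W)\times_{\pi_1(C)}\pi_1(C\setminus\Sigma).
\]
\item[(ii)] If all points of $C$ are good, then the fundamental group of a general fibre $W_t$ maps isomorphically onto the kernel of $\pi_1(W)\to\pi_1(C)$.
\end{itemize}
\end{lemma}
\begin{proof}
\textit{(i)}. Put $W'=W\setminus p^{-1}(\Sigma)$. By Nori's lemma \cite[Lemma 1.5]{Nori}, our assumption implies that the sequence
\[
\pi_1(W_t)\to\pi_1(W')\to\pi_1(C\setminus\Sigma)\to1
\]
is exact. Let $A$ be the image of the first map.

A good fibre is a connected divisor in a smooth variety and is smooth in codimension one. It is therefore normal and irreducible. Hence the kernel $L$ of $\pi_1(W')\to\pi_1(W)$ is normally generated by one meridian $\gamma_c$ for each $c\in\Sigma$.

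Embed $\ol W$ in $\mathbb P^a\times C$ and choose a general linear subspace of $\mathbb P^a$ cutting $p^{-1}(c)$ in a curve. This curve is smooth and transversal to $D$. Over a small disc around $c$, the same subspace therefore cuts out a topologically trivial family of punctured curves. The fundamental group of a nearby member surjects onto $\pi_1(W_t)$. Indeed, this holds for a general curve section by the Lefschetz theorem, and the smooth transversal curve sections form a connected, topologically locally trivial family. It follows that $\gamma_c$ centralises $A$. Since $A$ is normal, all of $L$ centralises $A$.

The kernel $L'$ of $\pi_1(C\setminus\Sigma)\to\pi_1(C)$ is free on a set of meridians, one for each point over $\Sigma$ in the universal cover of $C$. Lift these to conjugates $g_\alpha\gamma_cg_\alpha^{-1}$ in $\pi_1(W')$. For each fixed $c$, the $g_\alpha$ represent all elements of $\pi_1(C)$. The lifts generate a subgroup $L_0\subseteq L$ which maps isomorphically to $L'$. Every element of $\pi_1(W')$ lies in some $L_0g_\alpha A$, so every conjugate of $\gamma_c$ lies in $L_0$. Thus $L=L_0\simeq L'$, which is the assertion.

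\textit{(ii)}. Choose $\Sigma$ so that $W'\to C\setminus\Sigma$ is a fibre bundle. Its base is aspherical, so $A=\pi_1(W_t)$. By \textit{(i)}, $A$ maps isomorphically onto the kernel in question.
\end{proof}

\section{Lie algebras attached to Hermitian polynomials}\label{algebra}

\subsection{The construction}

Fix integers $n,e\ge1$. Let $k$ be the least positive integer such that
\begin{equation}\label{size}
2^{k-2}>6d^{2e+3},\qquad\text{where } d=n+1+k.
\end{equation}
Put $V_1=K^{n+1}$, $V_2=K^k$ and $V=V_1\oplus V_2$. The summand $V_2$ only serves to make room for the constructions of Section \ref{realisation sec}.

Let $P_{a,b}$ be the space of polynomial functions $V\to K$ which are homogeneous of degree $a$ in the coordinates and of degree $b$ in their conjugates. Writing $P_a=P_{a,0}$, we have $P_{a,b}=P_a\otimes_K\ol{P}_b$. Let $\Herm_a\subset P_{a,a}$ be the $\Q$-subspace of $\Q$-valued functions. It is a $\Q$-form of $P_{a,a}$. We identify $\Herm_1$ with the space of Hermitian forms on $V$.

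Let $F\in\Herm_{e+1}$ be a non-zero polynomial which depends only on the coordinates of $V_1$. Put
\[
Z=P_{e,e+1},\qquad \Theta=\Hom_\Q(\Herm_1,\Q).
\]
For $t\in\Hom_K(V,Z)=P_1\otimes Z$ define $t^\sharp\in P_{e+1,e+1}$ by $t^\sharp(v)=t(v)(v)$. Consider the $\Q$-vector spaces
\[
B_0=\{t\mid\Im t^\sharp=0\},\qquad B=\{t\mid\Im t^\sharp\in\Q F\}.
\]
Define $\nu\colon B\to\Q$ by $\Im t^\sharp=\nu(t)F$. The map $t\mapsto t^\sharp$ is surjective, so $\nu\ne0$ and $B_0$ is a hyperplane in $B$. The property on which everything rests is
\begin{equation}\label{key}
t\in B,\quad t(v)=0\quad\Longrightarrow\quad\nu(t)F(v)=0.
\end{equation}

\begin{df}
The rational Lie algebra $\g_F$ is the space $V\oplus B\oplus Z\oplus\Theta$, in which $Z\oplus\Theta$ is central, $[B,B]=0$, and
\[
[v,t]=t(v)\in Z,\qquad[v,v']=\big(\omega\mapsto\Im\omega(v,v')\big)\in\Theta
\]
for $v,v'\in V$ and $t\in B$.
\end{df}

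\begin{df}
The polynomial $F$ is \emph{anisotropic} if it has no zero in $V_1\setminus\{0\}$. It is \emph{split} if there are a basis $\xi_0,\ldots,\xi_n$ of linear forms on $V_1$ and elements $\eta_i\in P_{e,e}$ such that
\begin{equation}\label{split}
F=\sum_{i=1}^n\Im\big(\xi_i\,\ol{(\xi_i+\xi_0)}\,\eta_i\big).
\end{equation}
\end{df}

A split polynomial vanishes on the $2^n$ lines defined by $\xi_i\in\{0,-\xi_0\}$ for $1\le i\le n$. This is the grid mentioned in the introduction.

\subsection{Elements of rank one}

For $m\in P_1$ and $h\in\Herm_e$ put $t(m,h)=m\otimes\ol mh$. This element lies in $B_0$ and vanishes on $\ker m$.

Let $R$ be the kernel of the multiplication $P_1\otimes P_e\to P_{e+1}$, so that
\[
\mathcal P:=P_1\otimes P_e=P_{e+1}\oplus R.
\]
Contraction with $v\in V$ sends $m\otimes m'h-m'\otimes mh\in R$ to $(m(v)m'-m'(v)m)h$. Hence, for $v\neq0$,
\begin{equation}\label{contraction}
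R(v)=\{h\in P_e\mid h(v)=0\}.
\end{equation}

\begin{lemma}\label{rank one}
\begin{itemize}
\item[(i)] One has $B_0=\Herm_{e+1}\oplus(R\otimes\ol P_{e+1})$, and the elements $t(m,h)$ span $B_0$.
\item[(ii)] The evaluation map $V\otimes_\Q B_0\to Z$ is surjective. Its kernel is spanned by the tensors $v\otimes t(m,h)$ with $m(v)=0$.
\item[(iii)] The tensors $v\otimes t(v')-v'\otimes t(v)$, where $v,v'\in V$ and $t\in B_0$, span $V\otimes_\Q Z$.
\end{itemize}
In particular, $[\g_F,\g_F]=Z\oplus\Theta$.
\end{lemma}
\begin{proof}
\textit{(i)}. The decomposition follows from $\Hom_K(V,Z)=\mathcal P\otimes\ol P_{e+1}$. Let $\mathcal H$ be the space of Hermitian tensors in $\mathcal P\otimes\ol{\mathcal P}=P_{1,1}\otimes P_{e,e}$. It equals $\Herm_1\otimes_\Q\Herm_e$, so it is spanned by the tensors $|m|^2\otimes h$. The projection $\pi\colon\mathcal P\otimes\ol{\mathcal P}\to\mathcal P\otimes\ol P_{e+1}$ sends these to $t(m,h)$. Decomposing both factors, we see that $\pi(\mathcal H)=B_0$ and $\mathcal H\cap\ker\pi=\mathcal H\cap(R\otimes\ol R)$.

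\textit{(ii)}. Surjectivity holds because the products $\ol mh$ span $Z$ over $K$. Consider a $\Q$-bilinear form on $V\times B_0$ which vanishes on the listed tensors. Write it as $\Re\Phi$, with $\Phi$ linear over $K$ in the first argument. Then $\Phi$ vanishes on the same tensors, and we have to show that it factors through $Z$.

For fixed $h$ we have $\Phi(v,t(m,h))=\sum v_iQ_i(m)$, where the $Q_i$ have bidegree $(1,1)$ in the coordinates $m_i$ of $m$. The assumption gives $m_iQ_l=m_lQ_i$ for all $i,l$. So $Q_i$ is the product of $m_i$ and a linear form in $\ol m$ which does not depend on $i$. Therefore there is a $K$-linear form $\kappa$ on $P_e\otimes\ol{\mathcal P}$ with
\[
\Phi(v,\pi(\tilde t))=\kappa(\tilde t(v))\qquad\text{for all }\tilde t\in\mathcal H.
\]
The right side vanishes for Hermitian $\tilde t\in R\otimes\ol R$, hence for all $\tilde t\in R\otimes\ol R$. By \eqref{contraction}, $\kappa$ vanishes on $P_e\otimes\ol R$. Thus it descends to $Z$.

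\textit{(iii)}. A linear form on $V\otimes_\Q Z$ can be written as $v\otimes z\mapsto\Re\zeta_v(z)$, where $\zeta_v\in\Hom_K(Z,K)$ depends $\Q$-linearly on $v$. Suppose that it kills the listed tensors. Taking $t=t(m,h)$ with $m(v)=0$, we get $\zeta_v(\ol mP_{e,e})=0$. Hence, for fixed $h\in P_e$ and $v\ne0$, the form $\zeta_v(h\otimes\cdot)$ on $\ol P_{e+1}$ is a multiple of the evaluation at $v$. If $v,v'$ are independent over $K$, the evaluations at $v$, $v'$ and $v+v'$ are linearly independent, because $e+1\ge2$. Since $\zeta_{v+v'}=\zeta_v+\zeta_{v'}$, we conclude that $\zeta=0$.
\end{proof}

\subsection{Encoding an equation}

The conic in the next proof excludes solutions at infinity. It is modelled on R.~M.~Robinson's reduction of rational solvability to homogeneous equations (see \cite{Smo}).

\begin{prop}\label{encoding}
From $p\in\Z[t_1,\ldots,t_r]$ one can compute $n$, $e$ and $F$ as above, such that $F$ is split if $p$ has a rational zero and is anisotropic otherwise.
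\end{prop}
\begin{proof}
Let $\delta=\max(1,\deg p)$ and let $p^h(T_0,\ldots,T_r)=T_0^\delta p(T_1/T_0,\ldots,T_r/T_0)$. Put $n=2r+6$ and $e=2\delta-1$. For variables $u_0,\ldots,u_n$ write $\sigma=\sum u_i$ and
\begin{multline*}
G(u)=p^h(u_2,\,u_3-u_4,\ldots,u_{2r+1}-u_{2r+2})^2\\
+\sigma^{2\delta-2}\big((u_0-2u_1-u_2)^2+(u_0-u_2-u_3-\ldots-u_n)^2\big).
\end{multline*}
Substitute $u_i=|x_i|^2$, where $x_0,\ldots,x_n$ are the coordinates on $V_1$, and set
\[
F=G+\sigma^{2\delta-2}\sum_{i=1}^n\big(\Im x_i\ol x_0\big)^2.
\]

Suppose that $F(x)=0$ and $x\ne0$. Then each of the squares above vanishes. If $x_0=0$, the two linear equations in $u$ force $x=0$. So we may take $x_0=1$, and then all $x_i$ are rational. The equation $1=2x_1^2+x_2^2$ shows that $u_2\ne0$. Hence $p$ has a rational zero.

Conversely, let $(t_1,\ldots,t_r)$ be a rational zero of $p$. Write $t_l=y_l^2-z_l^2$ with $y_l,z_l\in\Q^\times$. Rational points are dense in the real conic $2a_1^2+a_2^2=1$, so we can choose one with $a_1a_2\ne0$ and $a_2$ small. Put $a_{2l+1}=a_2y_l$ and $a_{2l+2}=a_2z_l$. The positive rational number $1-a_2^2-\ldots-a_{2r+2}^2$ is a sum of four rational squares $a_{2r+3}^2+\ldots+a_n^2$. These can be taken non-zero, since rational points are then dense in the corresponding sphere.

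We have found $a_i\in\Q^\times$ with $G(1,a_1^2,\ldots,a_n^2)=0$. Thus $G$ lies in the ideal generated by the $u_i-a_i^2u_0$. Put $\xi_0=2x_0$ and $\xi_i=x_i/a_i-x_0$. Then
\[
\xi_i\,\ol{(\xi_i+\xi_0)}=a_i^{-2}(u_i-a_i^2u_0)+2\ii\,a_i^{-1}\Im x_i\ol x_0.
\]
So $F$ is a combination of the real and imaginary parts of these products with coefficients in $\Herm_e$. This is \eqref{split}.
\end{proof}

\section{The obstruction}\label{obstruction sec}

\begin{thrm}\label{obstruction}
If $\g_F$ is the Malcev Lie algebra of the fundamental group of a normal variety $X$, then $F$ is not anisotropic.
\end{thrm}

Fix such an $X$ and identify $H_1(X,\Q)$ with $V\oplus B$. Let $\wt X\to X$ be a resolution and let $\ol X$ be an snc compactification of $\wt X$. Since $X$ is normal, $\pi_1(\wt X)\to\pi_1(X)$ is surjective. So $H^1(X)$ is a mixed Hodge substructure of $H^1(\wt X)$.

\subsection{The Hodge structure}

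\begin{lemma}\label{no pencil}
No non-zero class in $H^1(X,\C)$ is pulled back along a dominant morphism $\wt X\to C$ to a smooth curve of negative Euler characteristic.
\end{lemma}
\begin{proof}
Such a class vanishes on the fibres of $\wt X\to X$, which are connected and projective. Hence no component of a fibre dominates $C$, and the morphism descends to $X$. Then $\pi_1(X)$ surjects onto a subgroup of finite index in $\pi_1(C)$. The Malcev Lie algebra of that subgroup is infinite-dimensional, which is a contradiction.
\end{proof}

\begin{prop}\label{hodge}
One has $W_{-2}H_1(X,\Q)=B$. Every $K$-subspace of the quotient $V$ is a Hodge substructure of weight $-1$.
\end{prop}
\begin{proof}
The Deligne bigrading defines an action of $\mathbb S=(\C^\times)^2$ on $H_1(X,\C)$. A rational subspace is a mixed Hodge substructure if and only if its complexification is $\mathbb S$-stable. The cup product is a morphism of mixed Hodge structures. So, by Sullivan's theorem, $\mathbb S$ also acts on $[\g_F,\g_F]_\C$, and the bracket is equivariant. Write $V_\C=V'\oplus V''$ and $Z_\C=Z'\oplus Z''$ for the eigenspace decompositions under $K$.

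\textbf{Step 1.} \textit{The spaces $B$, $V'$ and $V''$ are stable.} If $x\in B_\C$, then $\operatorname{ad}x$ has rank at most $2d$. Suppose that $x\in H_1(X,\C)$ has a non-zero component in $V_\C$. Applying $\operatorname{ad}x$ to $R\otimes\ol P_{e+1}\subset B_0$ and using \eqref{contraction}, we see that its rank is at least
\[
(\dim P_e-1)\dim P_{e+1}>2d.
\]
Hence $B_\C$ is $\mathbb S$-stable, and so is $Z_\C=[B,\g_F]_\C$. Thus $\mathbb S$ acts on $V_\C$ and on $\Theta_\C\simeq V'\otimes V''$, compatibly with the bracket
\[
(v,w)\mapsto v'\otimes w''-w'\otimes v''.
\]
The vectors whose centraliser for this bracket has dimension greater than one form the set $V'\cup V''$. As $\mathbb S$ is connected, it preserves $V'$ and $V''$. It therefore preserves $Z'$ and $Z''$ as well.

\textbf{Step 2.} \textit{The quotient $V$ is pure.} For $\alpha\in V'^*$ and $\beta\in V''^*$, the form $\alpha\wedge\beta$ comes from $\Theta_\C^*$, so $\alpha\cup\beta=0$. By (H2) and Lemma \ref{no pencil}, one of the spaces $V'^*$, $V''^*$ meets $F^1H^1(X,\C)$ trivially. That space has type $(0,1)$, and its conjugate has type $(1,0)$. So $V$ is pure of weight $-1$ with Hodge decomposition $V'\oplus V''$. This gives the second assertion.

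\textbf{Step 3.} \textit{The group $\mathbb S$ acts on $B_\C$ by scalars.} Let $P'_a$ and $P''_a$ be the spaces of forms of degree $a$ on $V'$ and $V''$. Then $Z'=P'_e\otimes P''_{e+1}$, $Z''=P'_{e+1}\otimes P''_e$, and
\[
B_\C=\{(t',t'')\in\Hom(V',Z')\oplus\Hom(V'',Z'')\mid t'^\sharp-t''^\sharp\in\C F\}.
\]
Fix $s\in\mathbb S$. It acts by scalars on $V'$ and on $V''$. So it acts on $B_\C$ by $(t',t'')\mapsto(s't',s''t'')$ for some $s'\in\operatorname{GL}(Z')$ and $s''\in\operatorname{GL}(Z'')$.

For general $m'\in P'_1$ and $m''\in P''_1$, the polynomial $F$ is not in the ideal $(m',m'')$. The elements of $B_\C$ which kill $\ker m'\oplus\ker m''$ are then exactly
\begin{equation}\label{complex rank one}
(m'\otimes m''h,\ m''\otimes m'h),\qquad h\in P'_e\otimes P''_e.
\end{equation}
They form an $s$-stable subspace. Hence $s'$ preserves $P'_e\otimes m''P''_e$ for general $m''$. Intersecting such subspaces, we see that $s'$ preserves $P'_e\otimes\C\mu$ whenever $\mu$ is a product of $e+1$ general linear forms. These products form an irreducible set which spans $P''_{e+1}$, so an endomorphism of $P''_{e+1}$ having all of them as eigenvectors is a scalar. It follows that $s'=s_1\otimes1$. In the same way $s''=1\otimes s_2$. The stability of \eqref{complex rank one} now gives $s_1\otimes1=1\otimes s_2$ on $P'_e\otimes P''_e$. So $s_1$ and $s_2$ are the same scalar.

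Thus the rational mixed Hodge structure $B$ has a single Hodge type. This type is symmetric, so by (H1) it is $(-1,-1)$.
\end{proof}

\subsection{Proof of Theorem \ref{obstruction}}

Suppose that $F$ is anisotropic. By Proposition \ref{hodge} and (H1), the images $t_D\in H_1(X,\Q)$ of the meridians span $B$, and the surjection $H_1(\wt X,\Q)\to V$ factors through $H_1(\ol X,\Q)$. Moreover, there is a morphism $a\colon\ol X\to A$ to an abelian variety of dimension $n+1\geq 2$ which induces the surjection $H_1(\ol X,\Q)\to V/V_2$. If the image of $a$ were a curve, its normalisation would have genus at least $2$, contrary to Lemma \ref{no pencil}. So the image has dimension at least $2$.

Let $D$ be a boundary component with $\nu(t_D)\ne0$. Every class in $H_1(D,\Z)$ is represented by a loop avoiding the other components. Such a loop can be pushed into a punctured tubular neighbourhood of $D$, where it commutes with the meridian. Its class $v\in V$ therefore satisfies $t_D(v)=0$. By \eqref{key} we get $F(v)=0$, so $v\in V_2$. Hence $a$ contracts $D$ to a point.

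Extend $\nu$ to a class in $H^1(X,\Q)$. By (H1), the divisor $\sum\nu(t_D)D$ is numerically trivial. It is non-zero, because the $t_D$ span $B$. Write it as $D_+-D_-$, with $D_\pm$ effective and without common components.

Consider the intersection form on the N\'eron--Severi space of $\ol X$, taken against a suitable power of an ample class. Let $h$ be the pull-back of an ample class on $A$. Then
\[
h\cdot h>0,\qquad h\cdot D_\pm=0,\qquad D_\pm\cdot D_\pm=D_+\cdot D_-\ge0.
\]
By the Hodge index theorem, $D_+$ and $D_-$ are numerically trivial. Being effective, they are zero. This is a contradiction.\qed

\section{A surface attached to the grid}\label{surface sec}

Fix elliptic functions $f$ and $g$ on $E$, of degrees $2$ and $3$, whose zeros and poles are simple and lie at torsion points. Let $\xi_0,\ldots,\xi_n$ be the coordinates on $E^{n+1}$. Put
\[
J_0=\{1,\ldots,n\}\times\{+,-\},\qquad m_{i,+}=\xi_i,\qquad m_{i,-}=\xi_i+\xi_0.
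\]
Given points $\alpha_1,\ldots,\alpha_n\in E$, put $\psi_{i,+}=f$ and $\psi_{i,-}=g(\cdot+\alpha_i)$. For $j\in J_0$, let $\Sigma_j$ be the set of zeros and poles of $\psi_j$. Let $\Pi_j=\pi_1(E\setminus\Sigma_j)$, and let $w_j\colon\Pi_j\to\Z$ be the winding number of $\psi_j$.

\begin{prop}\label{surface}
There are torsion points $\alpha_i$, a smooth surface $X$ and a morphism $X\to E^{n+1}$ with the following properties. Let $X^\circ\subset X$ be the open set on which $m_j\notin\Sigma_j$ for all $j\in J_0$.
\begin{itemize}
\item[(i)] The map $\pi_1(X^\circ)\to\O^{n+1}\times\prod_{j\in J_0}\Pi_j$ is injective. Its image consists of the tuples $(v,(\gamma_j))$ such that each $\gamma_j$ maps to $m_j(v)\in\pi_1(E)$ and the number $w_{i,+}(\gamma_{i,+})+w_{i,-}(\gamma_{i,-})$ does not depend on $i$.
\item[(ii)] Let $(c,c')\in\Sigma_{i,+}\times\Sigma_{i,-}$ consist of a zero and a pole, in either order. Then there is a point $x\in X$ at which $m_{i,+}-c$ and $m_{i,-}-c'$ vanish to order exactly one, while $m_j(x)\notin\Sigma_j$ for the other $j\in J_0$.
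\item[(iii)] Some point $x^*\in X^\circ$ maps to a torsion point of $E^{n+1}$.
\end{itemize}
\end{prop}

The open surface will be given in $E^{n+1}\times\C^\times$ by the equations
\[
f(\xi_i)\,g(\xi_i+\xi_0+\alpha_i)=\beta_i\phi,\qquad i=1,\ldots,n,
\]
where $\phi$ is the coordinate on $\C^\times$ and the $\beta_i$ are constants.

\begin{proof}
\textbf{Step 1.} \textit{The fibre product.} Let $\Sigma_f$ and $\Sigma_g$ be the sets of zeros and poles of $f$ and $g$. Let $T^\circ$ be the graph of $f(z)g(w)$ over $(E\setminus\Sigma_f)\times(E\setminus\Sigma_g)$, and let $T$ be its closure in $E\times E\times\C^\times$. The surface $T$ is smooth. The complement $T\setminus T^\circ$ is the disjoint union of the curves $\{(c,c')\}\times\C^\times$, where $(c,c')$ consists of a zero and a pole. Each of $z-c$ and $w-c'$ is a local equation of such a curve.

Let $G=E\times\C^\times$, with coordinates $(\xi_0,\phi)$. For $(\alpha,\beta)\in G$ consider the proper map
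\[
T\to G,\qquad(z,w,s)\mapsto(w-z-\alpha,\ s/\beta).
\]
It is finite: since $\deg f\ne\deg g$, no function $f(z)g(z+c)$ is constant.

Put $X_0=X_0^\circ=G$. Define inductively $X_i=X_{i-1}\times_GT$ and $X_i^\circ=X_{i-1}^\circ\times_GT^\circ$, using a general pair $(\alpha_i,\beta_i)$. Let $\xi_i$ be the coordinate $z$ on the new factor. By Kleiman's transversality theorem \cite{Kle}, $X_i$ is smooth of pure dimension $2$, and the boundary curves of the two factors pull back to smooth reduced curves. These are disjoint for general $\alpha_i$, because they lie over different values of $\xi_0$. The surface $X_i$ is finite and surjective over both factors and over $G$. We shall see below that $X_i^\circ$ is connected. Then $X=X_n$ satisfies \textit{(ii)}.

At each step only a proper closed set of pairs $(\alpha_i,\beta_i)$ has to be avoided. We may therefore take $\alpha_i$ torsion and $\beta_i=f(z_i)g(z_i+\alpha_i)$ with $z_i$ torsion. The point with $\xi_0=0$, $\phi=1$ and $\xi_i=z_i$ then gives \textit{(iii)}.

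\textbf{Step 2.} \textit{A threefold.} Fix $i$ and write $\alpha=\alpha_i$. Let $S$ be a smooth projective compactification of $X_{i-1}$ such that $\partial S=S\setminus X_{i-1}^\circ$ is snc and $\xi_0,\phi$ extend to morphisms to $E$ and $\mathbb P^1$. Since $X_{i-1}$ is finite over $G$, we have $S\setminus X_{i-1}=\phi^{-1}\{0,\infty\}$. On $S\times E$, with coordinate $z$ on the second factor, put $w=z+\xi_0+\alpha$. Define
\[
W=\{(x,z)\in X_{i-1}^\circ\times E\mid z\notin\Sigma_f,\ w\notin\Sigma_g\},\qquad u=f(z)g(w)/\phi\colon W\to\C^\times.
\]
Thus $X_i^\circ=u^{-1}(\beta_i)$. For general $\alpha$, the complement $\Delta$ of $W$ in $S\times E$ is snc, and $\Sigma_g-\alpha$ consists of good points for the map $z+\xi_0$ on $X_{i-1}^\circ\times(E\setminus\Sigma_f)\subset S\times E$. Lemma \ref{pencil}\textit{(i)} gives
\begin{equation}\label{pi W}
\pi_1(W)=\big(\pi_1(X_{i-1}^\circ)\times\Pi_{i,+}\big)\times_{\pi_1(E)}\Pi_{i,-}.
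\end{equation}

\textbf{Step 3.} \textit{For general $\alpha$, the section $\dlog u$ of $\Omega^1_{S\times E}(\log\Delta)$ has finitely many zeros.} Let $\mathcal Z\subset S\times\C$ be the set of pairs $(x,\kappa)$ such that $\dlog\phi=\kappa\,d\xi_0$ in the fibre of $\Omega^1_S(\log\partial S)$ at $x$. The two forms are independent at a general point of $S$. They do not vanish simultaneously along a curve, since such a curve would lie in $X_{i-1}$ and be contracted by the finite map to $G$. Hence $\dim\mathcal Z\le1$.

The residue of $\dlog u$ is non-zero along the divisors $z\in\Sigma_f$ and $w\in\Sigma_g$, so $\dlog u$ has no zeros on them. At a zero $(x,z)$ we therefore have
\[
(x,\kappa)\in\mathcal Z,\qquad\text{where }\kappa=\frac{g'}{g}(w)=-\frac{f'}{f}(z).
\]
The set of quadruples $(x,\kappa,z,w)$ satisfying these conditions does not depend on $\alpha$ and has dimension at most $1$. For general $\alpha$, only finitely many of them satisfy $w-z-\xi_0(x)=\alpha$.

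\textbf{Step 4.} \textit{The fundamental group.} Blow up intersections of zero and polar components of $u$ repeatedly, until $u$ becomes a morphism to $\mathbb P^1$. The logarithmic cotangent bundle pulls back isomorphically under these blow-ups, and their centres avoid the zeros of $\dlog u$. So $\dlog u$ still has finitely many zeros. At every other point over $\C^\times$, the map $u$ is a submersion on the stratum through that point. Hence the smoothness conditions in the definition of a good point hold for every fibre over $\C^\times$.

In particular, these fibres are reduced, so the Stein factorisation of $u$ is \'etale over $\C^\times$. It is trivial, because $u$ has a simple zero and so is not a proper power. Thus the fibres are connected. By Lemma \ref{pencil}\textit{(ii)}, the surface $X_i^\circ$ has fundamental group $\ker(u_*\colon\pi_1(W)\to\Z)$. In terms of \eqref{pi W}, this kernel is given by the condition that $w_{i,+}+w_{i,-}$ equals the winding number of $\phi$. Assertion \textit{(i)} follows by induction on $i$.
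\end{proof}

\section{The realisation theorem}\label{realisation sec}

\begin{thrm}\label{realisation}
If $F$ is split, then there is a smooth variety of dimension at least $2$ whose fundamental group is nilpotent with Malcev Lie algebra $\g_F$.
\end{thrm}

Take the forms $\xi_i$ of \eqref{split} as coordinates on $V_1$. This identifies $V$ with $H_1(E^d,\Q)$. Put $\Lambda=\O^d=\pi_1(E^d)$. Keep the notation of Section \ref{surface sec}, so that $X\times E^k$ maps to $E^d$. Define elements of $\Hom_K(V,Z)$ by
\[
\tau_{i,+}=m_{i,+}\otimes\ol m_{i,-}\,\eta_i,\qquad\tau_{i,-}=-m_{i,-}\otimes\ol m_{i,+}\,\ol\eta_i.
\]
They need not lie in $B$, but they satisfy
\begin{equation}\label{main residues}
\Im\tau_{i,+}^\sharp=\Im\tau_{i,-}^\sharp,\qquad\sum_{i=1}^n\Im\tau_{i,+}^\sharp=F.
\end{equation}
Let $U_i\subset P_1$ be spanned by $\xi_0$, $\xi_i$ and the coordinates of $V_2$. Let $B_i\subseteq B_0$ be spanned by the $t(m,h)$ with $m\in U_i$. Separating the real and imaginary parts of $\eta_i$, we see that $\tau_{i,+}-\tau_{i,-}\in B_i$.

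\subsection{Auxiliary directions}

\begin{lemma}\label{directions}
There are a finite set $J_1$ and non-zero elements $\tau_j=t(m_j,h_j)$, $j\in J_1$, where $m_j\in\Hom_\O(\Lambda,\O)$, with the following properties. Write $\ell_j$ for the restriction of $m_j$ to $\O^k\subset V_2$.
\begin{itemize}
\item[(a)] There are three disjoint subsets of $J_1$, over each of which the $\tau_j$ span $B_0$.
\item[(b)] The kernel of $V\otimes_\Q B_0\to Z$ equals $\sum_j\ker m_j\otimes\tau_j$.
\item[(c)] For $1\le i\le n$, the $\tau_j$ with $m_j\in U_i$ span $B_i$.
\item[(d)] Any three of the $\ell_j$ are linearly independent over $K$.
\item[(e)] For $j\ne l$, the map $(\ell_j,\ell_l)\colon\O^k\to\O^2$ is surjective.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{rank one}, conditions (a)--(c) can be met with
\[
|J_1|\le(3+2d+n)\dim_\Q B_0\le6d^{2e+3}.
\]
Fix the $h_j$, and let each $m_j$ vary in $P_1$, or in $U_i$ if it was chosen for (c). Write $\ell_j=(\ell_j',\ell_j'')\in K^2\oplus K^{k-2}$. Conditions (a)--(d) and the condition $\delta:=\prod_{j\ne l}\det(\ell'_j,\ell'_l)\ne0$ hold on a non-empty Zariski open subset of this $\Q$-vector space of parameters. Choose an integral point of that subset and fix its components $\ell_j'$.

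By \eqref{size}, there are distinct non-zero vectors $\epsilon_j\in\{0,1\}^{k-2}$, $j\in J_1$. Congruence classes are Zariski dense, so we can change the other components, staying integral and inside the open set, to achieve $\ell_j''\equiv\epsilon_j\pmod\delta$. Two distinct non-zero vectors with entries $0$ and $1$ are independent over every field. Hence $\ell_j$ and $\ell_l$ are independent modulo every prime of $\O$, whether or not it divides $\delta$. This gives (e).
\end{proof}

By (c), there are vectors $\mu^i\in\Q^{J_1}$, supported on the indices with $m_j\in U_i$, such that
\begin{equation}\label{mu}
\tau_{i,+}-\tau_{i,-}+\sum_{j\in J_1}\mu^i_j\tau_j=0.
\end{equation}
Call $\lambda\in\Q^{J_1}$ a \emph{relation} if $\sum\lambda_j\tau_j=0$. Using (a), choose a finite set $\mathcal L=-\mathcal L$ of non-zero relations such that:
\begin{itemize}
\item[(L1)] $\mathcal L$ spans the space of relations;
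\item[(L2)] for each $j$ there are $\lambda,\lambda'\in\mathcal L$ with $\lambda_j=\lambda'_j=1$, whose supports meet only in $j$, and with $\lambda-\lambda'\in\mathcal L$;
\item[(L3)] for all $i$ and $j$, the number $\mu^i_j$ belongs to the set $\mathcal V_j:=\{0\}\cup\{\lambda_j\mid\lambda\in\mathcal L\}$.
\end{itemize}

\subsection{Random divisors}

We now distribute the values $\mathcal V_j$ over torsion points of $E$ so that all combinations of values occur, and occur evenly.

\begin{lemma}\label{random}
Let $0<\epsilon<1$. For all large $N$ there are surjective functions $\rho_j\colon E[N]\to\mathcal V_j$, $j\in J_1$, with $\sum_c\rho_j(c)=0$ and with the following property. Let $s\in E[N]^{J_1}$, $\lambda\in\prod\mathcal V_h$, $j\ne l$ and $c,c'\in E[N]$. Then the number of $y\in E[N]^k$ such that
\[
\ell_j(y)+s_j=c,\qquad\ell_l(y)+s_l=c',\qquad\rho_h(\ell_h(y)+s_h)=\lambda_h\ \text{ for all }h\ne j,l
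\]
lies between $1-\epsilon$ and $1+\epsilon$ times $N^{2k-4}\prod_{h\ne j,l}|\mathcal V_h|^{-1}$.
\end{lemma}
\begin{proof}
Choose all the values $\rho_h(c)$ independently and uniformly. By (e), the first two equations define a coset with $N^{2k-4}$ elements. Let $\chi$ be the proportion of its elements which satisfy the other equations. The expectation of $\chi$ is $\prod_{h\ne j,l}|\mathcal V_h|^{-1}$.

By (d), each $\ell_h$ with $h\ne j,l$ maps this coset onto a coset of a subgroup of bounded index in $E[N]$. So changing one of the $O(N^2)$ random values changes $\chi$ by $O(N^{-2})$. By the bounded differences inequality \cite{McD}, a deviation of $\chi$ from its expectation by a fixed positive amount has probability at most $2\exp(-\kappa N^2)$, with $\kappa>0$ independent of $N$. The same bound applies to the frequency of each value of each $\rho_h$.

The number of choices of $s,\lambda,j,l,c,c'$ is polynomial in $N$. Hence there is an outcome in which all these quantities are within $o(1)$ of their expectations. Replace $o(N^2)$ values by $0$ so that opposite values occur equally often. This changes each $\chi$ by $o(1)$ and makes the sums zero.
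\end{proof}

Fix $\epsilon<1/(6|J_1|)$. Take $N$ large and such that $E[N]$ contains the sets $\Sigma_j$, $j\in J_0$, and the coordinates of $x^*$. Extend the functions $\rho_j$ of the lemma by zero to $E$, and regard them as $\Q$-divisors. They have degree zero and torsion support, so $\rho_j=\operatorname{div}\psi_j$ for some $\psi_j\in\C(E)^\times\otimes\Q$. Define $\Sigma_j$, $\Pi_j$ and $w_j\colon\Pi_j\to\Q$ for $j\in J_1$ as in Section \ref{surface sec}. For $j\in J_0$ put $\rho_j=\operatorname{div}\psi_j$. Finally, put $J=J_0\sqcup J_1$.

\subsection{The variety}

Let $Y^\circ\subset X\times E^k$ be the open set on which $m_j\notin\Sigma_j$ for all $j\in J$. It is obtained from $X^\circ\times E^k$ by removing fibres of the maps $m_j$, $j\in J_1$, one map at a time. Let $\ol X$ be an snc compactification of $X^\circ$. By (d) and (e), at each stage the map $m_j\colon\ol X\times E^k\to E$ has connected fibres and all points of $E$ are good. Lemma \ref{pencil}\textit{(i)} and Proposition \ref{surface} therefore give
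\begin{equation}\label{pi open}
\pi_1(Y^\circ)=\left\{(v,(\gamma_j))\in\Lambda\times\prod_{j\in J}\Pi_j\ \middle|\
\begin{array}{l}\gamma_j\text{ maps to }m_j(v)\text{ for all }j,\\
w_{i,+}(\gamma_{i,+})+w_{i,-}(\gamma_{i,-})\text{ is independent of }i\end{array}\right\}.
\end{equation}

Consider a divisorial valuation centred at a point $P\in X\times E^k$. Its \emph{multiplicity} $n_j$ is the order of $m_j-m_j(P)$ if $m_j(P)\in\Sigma_j$, and is zero otherwise. Its \emph{residue} is
\[
\sum_{j\in J}n_j\,\rho_j(m_j(P))\,\tau_j\in\Hom_K(V,Z).
\]
The \emph{pattern} of $P$ is the vector $(\rho_j(m_j(P)))_{j\in J_1}$. We select finitely many valuations, of three types. In each of them $y$ denotes a point of $E[N]^k$.

\textit{Type I.} The blow-ups of all points $(x^*,y)$ whose pattern belongs to $\mathcal L$.

\textit{Type II.} Let $j\in J_1$, and let $q,q_0\in\mathcal V_j$ be non-zero with $q/q_0=a/b>1$, where $a,b$ are coprime positive integers. Choose $\lambda\in\mathcal L$ with $\lambda_j=q$. By Lemma \ref{random}, there is a point $P=(x^*,y)$ whose pattern is $\lambda$ with the entry $q$ at $j$ replaced by $q_0$. Complete $m_j-m_j(P)$ to local coordinates at $P$. Take the monomial valuation of weight $a$ on this coordinate and weight $b$ on the others. Then $n_j=a$, and $n_l=b$ for the other $l$ in the support of $\lambda$.

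\textit{Type III.} For each $i$ and each pair $(c,c')$ as in Proposition \ref{surface}\textit{(ii)}, let $x$ be the point given there. Take the blow-up of a point $(x,y)$ with pattern $\rho_{i,+}(c)\mu^i$.

Let us check that the last point exists. If $m_j(x,0)\notin E[N]$, then the $j$-th entry of the pattern of $(x,y)$ is zero for all $y$. In this case $m_j\notin U_i$, because $\xi_0(x)$ and $\xi_i(x)$ lie in $E[N]$, and so $\mu^i_j=0$ as well. The other entries can be prescribed by Lemma \ref{random} and (L3).

All the selected valuations have residue zero. For types I and II this holds because $\mathcal L$ consists of relations, and for type III it is \eqref{mu}. By Lemma \ref{random} and the definition of type III we also have:
\begin{itemize}
\item[$(*)$] for every $j\in J$ and $c\in\Sigma_j$, some valuation of type I or III has $m_j(P)=c$ and $n_j=1$.
\end{itemize}

Choose a smooth compactification of $Y^\circ$ which dominates $\ol X\times E^k$ and on which the selected valuations appear as divisors. Let $Y$ be the union of $Y^\circ$ and of those points of the selected divisors at which the boundary is smooth. Then $Y$ is a smooth variety mapping to $E^d$, and $\pi_1(Y)$ is the quotient of \eqref{pi open} by the meridians of the selected divisors. Such a meridian has $v=0$. Its component in $\Pi_j$ is conjugate to the $n_j$-th power of a meridian of $m_j(P)$.

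\subsection{The upper bound}

\begin{prop}\label{upper}
The group $\pi_1(Y)$ is nilpotent, of Hirsch length at most
\[
\dim_\Q(V\oplus B\oplus Z)+n.
\]
\end{prop}
\begin{proof}
Let $\Pi_j^0=\ker(\Pi_j\to\pi_1(E))$. This group is generated by the conjugates of the meridians of the points of $\Sigma_j$. Its abelianisation is the free module over the group ring $\Z[\pi_1(E)]$ on the classes $[j,c]$ of these meridians, $c\in\Sigma_j$. We let $\Lambda$ act on it through $m_j$.

\textbf{Step 1.} \textit{The commutator subgroup of each $\Pi_j^0$ dies in $\pi_1(Y)$.} Let $c\in\Sigma_j$, let $r$ be the meridian of a valuation given by $(*)$, and let $\gamma\in\Pi_j^0$. There is an element of \eqref{pi open} whose $j$-th component is $\gamma$ and which is trivial in all other places where $r$ is non-trivial. For $j\in J_1$, take $\gamma$ itself. For $j=(i,\pm)$, put suitable powers of meridians in the places $(l,+)$ with $l\ne i$, to equalise the winding numbers.

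The commutator of this element with $r$ is $[\gamma,r_j]$, placed in the $j$-th factor, and it dies in $\pi_1(Y)$. The group \eqref{pi open} surjects onto $\Pi_j$, so the same holds for all conjugates of $r_j$. The claim follows.

Let $M$ be the quotient of the $\Z[\Lambda]$-module $\bigoplus_j(\Pi_j^0)^{\mathrm{ab}}$ by the submodule generated by the selected meridians. The $n$ numbers $w_{i,+}+w_{i,-}$ define a surjection from $M$ to $\Z^n/\Z(1,\ldots,1)\simeq\Z^{n-1}$. By \eqref{pi open} and the claim, there is an exact sequence
\begin{equation}\label{metabelian}
1\to\ker(M\to\Z^{n-1})\to\pi_1(Y)\to\Lambda\to1.
\end{equation}

\textbf{Step 2.} \textit{Nilpotency.} Let $j$, $c$ and $r$ be as above. For every other index $l$ with $n_l\neq0$, the map $(m_j,m_l)\colon\Lambda\to\O^2$ is surjective. This follows from (e) and from the definition of $m_{i,\pm}$. Given $\omega\in\pi_1(E)$, choose $v_l\in\Lambda$ with $m_l(v_l)=0$ and $m_j(v_l)=\omega$. Apply the element $\prod_l(v_l-1)$ of the group ring to $r$. It kills all components except the $j$-th, and we get
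\[
(\omega-1)^{|J|}\,[j,c]=0\quad\text{in }M.
\]
Hence $M$ is finitely generated over $\Z$ and is killed by a power of the augmentation ideal $I\subset\Z[\Lambda]$. By \eqref{metabelian}, $\pi_1(Y)$ is nilpotent.

Put $\gr_a=I^aM_\Q/I^{a+1}M_\Q$. The sum of these spaces is a graded module over $\operatorname{Sym}_\Q V$. It is generated by the classes $[j,c]\in\gr_0$, and $[j,c]$ is killed by $\ker m_j$. Each selected valuation gives the equation $\sum_jn_j[j,m_j(P)]=0$ in $\gr_0$.

\textbf{Step 3.} \textit{For $j\in J_1$, the class $[j,c]\in\gr_0$ depends only on $j$ and $\rho_j(c)$.} Fix $\lambda\in\mathcal L$ and a linear form $\theta\colon\gr_0\to\R$. For $j$ in the support of $\lambda$, consider the function $\theta_j(c)=\theta([j,c])$ on $C_j=\rho_j^{-1}(\lambda_j)$. Let $\ol\theta_j$ be its mean, and let $\delta$ be the largest of the differences $\max\theta_j-\min\theta_j$.

For every point $P=(x^*,y)$ with pattern $\lambda$, the valuation of type I gives $\sum_j\theta_j(m_j(P))=0$. Fix $j$ and $c\in C_j$, and average this identity over those $P$ with $m_j(P)=c$. By Lemma \ref{random}, for $l\ne j$ the distribution of $m_l(P)$ on $C_l$ is uniform up to a factor between $1-3\epsilon$ and $1+3\epsilon$. Therefore
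\[
\Big|\theta_j(c)+\sum_{l\ne j}\ol\theta_l\Big|\le3\epsilon|J_1|\delta.
\]
This gives $\delta\le6\epsilon|J_1|\delta$, so $\delta=0$. Every non-zero element of $\mathcal V_j$ is the $j$-th entry of some $\lambda\in\mathcal L$, so the claim follows.

\textbf{Step 4.} \textit{The degree zero part.} For $j\in J_1$, write $[j,c]=T_j(\rho_j(c))$. Comparing a valuation of type II with one of type I for the same $\lambda$, we get $aT_j(q_0)=bT_j(q)$. So $T_j(q)/q$ depends only on the sign of $q$.

Take $\lambda,\lambda'$ as in (L2). Add the equations of type I for $\lambda$ and $-\lambda'$, and subtract the one for $\lambda-\lambda'$. What remains is $T_j(1)+T_j(-1)=0$. Thus $T_j(q)=qT_j(1)$ for all $q$. By (L1) and (a), there is a linear map
\[
\iota\colon B_0\to\gr_0,\qquad\iota(\tau_j)=T_j(1).
\]
Its image contains $[j,c]$ for all $j\in J_1$.

The valuations of type III give
\begin{equation}\label{type three}
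[(i,+),c]+[(i,-),c']\in\iota(B_0)
\end{equation}
whenever $(c,c')$ consists of a zero and a pole. So, modulo $\iota(B_0)$, the classes with a given index $i$ span a space of dimension at most $2$. Hence $\dim\gr_0\le\dim B_0+2n$.

\textbf{Step 5.} \textit{Higher degrees.} The two terms of \eqref{type three} are killed by $\ker m_{i,+}$ and by $\ker m_{i,-}$ respectively, and these kernels together span $V$. It follows that $V$ maps each of the two terms into $V\cdot\iota(B_0)$. Thus $\gr_1=V\cdot\iota(B_0)$. By (b), the surjection $V\otimes B_0\to\gr_1$ factors through $Z$. Then $\gr_2$ is a quotient of $V\otimes Z$ in which $v\otimes t(v')=v'\otimes t(v)$ for all $t\in B_0$. By Lemma \ref{rank one}\textit{(iii)}, $\gr_2=0$.

We conclude that $\dim M_\Q\le\dim B-1+2n+\dim Z$. The bound now follows from \eqref{metabelian}.
\end{proof}

\subsection{Proof of Theorem \ref{realisation}}

It remains to construct a sufficiently large quotient of the fundamental group. We do this with iterated integrals of length two, as in the construction of the second Albanese map in \cite{HZ}.

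\textbf{Step 1.} \textit{The part $V\oplus B\oplus Z$.} Identify $V_\R$ with the universal cover $\C^d$ of $E^d$, and extend each $\tau_j$ to a complex linear map $V_\R\to Z_\R$. Lift the image of a loop $\gamma$ in $Y^\circ$ to a path $\wt\gamma$ in $\C^d$ with a fixed initial point. Let $v(\gamma)\in\Lambda$ be its class, and put
\[
t(\gamma)=\sum_{j\in J}w_j(\gamma_j)\tau_j,\qquad
z(\gamma)=\frac1{2\pi\ii}\sum_{j\in J}\int_{\wt\gamma}\tau_j(x)\,\dlog\psi_j(m_j(x))\in Z_\R.
\]
The $j$-th integrand is holomorphic and depends only on the variable $m_j(x)$, so it is closed. By \eqref{main residues} and \eqref{pi open} we have $t(\gamma)\in B$, and $\nu(t(\gamma))$ is the common value of the numbers $w_{i,+}+w_{i,-}$. The map $\gamma\mapsto(v(\gamma),t(\gamma),z(\gamma))$ is a homomorphism to $(V\oplus B\oplus Z)_\R$ with the multiplication
\[
(v,t,z)(v',t',z')=(v+v',\ t+t',\ z+z'+t'(v)).
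\]
The Lie algebra of this group is $(\g_F/\Theta)_\R$.

Let $\gamma$ be the meridian of a selected valuation with centre $P$. Then $v(\gamma)=0$, and $t(\gamma)$ is the residue of the valuation, which is zero. By the residue theorem, $z(\gamma)=t(\gamma)(\wt P)=0$, where $\wt P\in\C^d$ is a suitable lift of the image of $P$. So our homomorphism descends to $\pi_1(Y)$.

The induced map $(v,t)\colon H_1(Y,\Q)\to V\oplus B$ is surjective. Indeed, $v$ maps $\pi_1(Y^\circ)$ onto $\Lambda$. The meridians in the factors $\Pi_j$, $j\in J_1$, give non-zero multiples of the $\tau_j$, which span $B_0$. Finally, the group \eqref{pi open} contains an element with $v=0$ and $\nu(t)=1$.

\textbf{Step 2.} \textit{The part $\Theta$.} The rational N\'eron--Severi space of $E^d$ is $\Herm_1$, and it has dimension $d^2$. For $1\le i\le n$, let $L_i$ be the line bundle on $E^d$ of the divisor
\[
m_{i,+}^*(\text{zeros of }\psi_{i,+})-m_{i,-}^*(\text{poles of }\psi_{i,-}).
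\]
The classes $c_1(L_i)=2|m_{i,+}|^2-3|m_{i,-}|^2$ are linearly independent. The displayed divisor misses the image of $Y^\circ$, and its order along each selected valuation is either $0$ or $1-1=0$. So $L_i$ becomes trivial on $Y$.

Choose line bundles $L_{n+1},\ldots,L_{d^2}$ whose classes complete these to a basis of $\Herm_1$. Let $Y'\to Y$ be the pull-back of the principal $(\C^\times)^{d^2-n}$-bundle which they define. Then $\pi_1(Y')$ is a central extension of $\pi_1(Y)$ by a quotient of $\Z^{d^2-n}$. By Proposition \ref{upper}, it is nilpotent, and its Malcev Lie algebra $\g$ satisfies
\begin{equation}\label{dimension}
\dim\g\le\dim\g_F.
\end{equation}

The map $Y'\to E^d$ lifts to the principal $(\C^\times)^{d^2}$-bundle defined by all the $L_i$. The fundamental group of this bundle is the central extension of $\Lambda$ given by the Chern classes. Its Lie algebra is $V\oplus\Theta=\g_F/(B\oplus Z)$.

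\textbf{Step 3.} \textit{Comparing the Lie algebras.} The algebra $\g_F$ is the fibre product over $V$ of $\g_F/\Theta$ and $\g_F/(B\oplus Z)$. Steps 1 and 2 therefore give a homomorphism $\g_\R\to(\g_F)_\R$. The induced map on abelianisations is surjective and defined over $\Q$. Hence the homomorphism is surjective, and by \eqref{dimension} it is an isomorphism.

In particular, $\g$ is $2$-step nilpotent, and we have a rational isomorphism of the abelianisations of $\g$ and $\g_F$. It identifies the kernels of the two brackets, since this can be checked over $\R$. Thus $\g\simeq\g_F$.\qed

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Compute $F$ from $p$ by Proposition \ref{encoding}. Compute bases $(x_a)$ of $V\oplus B$ and $(z_c)$ of $Z\oplus\Theta$, and rescale the second so that the structure constants $n_{ab}^c$ of $\g_F$ are integers. Let $\Gamma_p$ be generated by elements $x_a$ and central elements $z_c$, subject to the relations $[x_a,x_b]=\prod_cz_c^{n_{ab}^c}$. This is a torsion-free $2$-step nilpotent group with Malcev Lie algebra $\g_F$.

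If (i) holds, then $F$ is split, and (ii) follows from Theorem \ref{realisation} and Lemma \ref{commensurable}. Clearly (ii) implies (iii). If (i) fails, then $F$ is anisotropic, and (iii) fails by Theorem \ref{obstruction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{undecidable}]
Suppose that a group commensurable with $\Gamma_p$ is the fundamental group of a normal variety. Then a finite \'etale cover of that variety satisfies (iii) of Theorem \ref{main}. So, for the group $\Gamma_p$, each of the properties in the corollary is equivalent to the existence of a rational zero of $p$. The latter is undecidable by \cite{OAI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattices}]
Take $n=e=1$, and for $q=1,2$ put
\[
F_q=\Big(\frac{|x_1|^2}{q}-|x_0|^2\Big)^2+\frac{(\Im x_1\ol x_0)^2}{q}.
\]
The polynomial $F_1$ is split, with $\xi_0=2x_0$ and $\xi_1=x_1-x_0$. The polynomial $F_2$ is anisotropic, because $2$ is not a rational square. The substitution $x_1\mapsto\sqrt2\,x_1$ is a complex linear automorphism of $V_\R$ which turns $F_2$ into $F_1$. Hence $(\g_{F_1})_\R\simeq(\g_{F_2})_\R$.

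Let $\Gamma$ and $\Gamma'$ be lattices corresponding to these two rational forms. The first is the fundamental group of a smooth affine surface by Theorem \ref{realisation} and Lemma \ref{commensurable}. The assertion about the second follows from Theorem \ref{obstruction}, applied to a finite \'etale cover. Both lattices are cocompact in the same Lie group, so they are quasi-isometric.
\end{proof}

\section{Conclusion}\label{conclusion}

Our results leave the following questions open.

\medskip
\textbf{1. The compact case.} The rational zero in Theorem \ref{obstruction} comes from a divisor at infinity, and Proposition \ref{hodge} shows that the groups $\Gamma_p$ are never fundamental groups of smooth projective varieties.

\begin{q}
Is there an algorithm which decides whether a finitely generated nilpotent group is the fundamental group of a compact K\"ahler manifold?
\end{q}

\textbf{2. Small ranks.} The groups $\Gamma_p$ are large, and their Hirsch length grows with the degree and the number of variables of $p$.

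\begin{q}
Up to which Hirsch length is quasi-projectivity of torsion-free nilpotent groups decidable? Up to which Hirsch length does it depend only on the real Malcev Lie algebra?
\end{q}

\textbf{3. Finite quotients.} Theorem \ref{lattices} concerns the real place. One can ask the same question at the finite places.

\begin{q}
Are there finitely generated torsion-free nilpotent groups with isomorphic profinite completions, of which exactly one is quasi-projective?
\end{q}

\begin{thebibliography}{ABCKT96}

\bibitem[AC25]{AC} R. Aguilar Aguilar, F. Campana. The nilpotent quotients of normal quasi-projective varieties with proper quasi-Albanese map. \emph{Pure Appl. Math. Q.} 21 (2025), 911--929.

\bibitem[ABCKT96]{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick, D. Toledo. \emph{Fundamental groups of compact K\"ahler manifolds.} American Mathematical Society, 1996.

\bibitem[AN99]{AN} D. Arapura, M. Nori. Solvable fundamental groups of algebraic varieties and K\"ahler manifolds. \emph{Compositio Math.} 116 (1999).

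\bibitem[Bau97]{Bau} I. Bauer. Irrational pencils on non-compact algebraic manifolds. \emph{Internat. J. Math.} 8 (1997).

\bibitem[Cam95]{Camp} F. Campana. Remarques sur les groupes de K\"ahler nilpotents. \emph{Ann. Sci. \'Ecole Norm. Sup.} 28 (1995).

\bibitem[CDHP26]{CDHP} J. Cao, Y. Deng, C. D. Hacon, M. P\u{a}un. Two-step nilpotent monodromy of local systems on special varieties. arXiv:2603.14539.

\bibitem[CT95]{CT} J. Carlson, D. Toledo. Quadratic presentations and nilpotent K\"ahler groups. \emph{J. Geom. Anal.} 5 (1995).

\bibitem[Cat00]{Cat} F. Catanese. Fibred surfaces, varieties isogenous to a product and related moduli spaces. \emph{Amer. J. Math.} 122 (2000).

\bibitem[Del71]{Del} P. Deligne. Th\'eorie de Hodge II, III. \emph{Publ. Math. IH\'ES} 40 (1971) and 44 (1974).

\bibitem[DPS09]{DPS} A. Dimca, \c{S}. Papadima, A. Suciu. Non-finiteness properties of fundamental groups of smooth projective varieties. \emph{J. Reine Angew. Math.} 629 (2009).

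\bibitem[GM88]{GM} M. Goresky, R. MacPherson. \emph{Stratified Morse theory.} Springer, 1988.

\bibitem[GS80]{GS} F. Grunewald, D. Segal. Some general algorithms. II: Nilpotent groups. \emph{Ann. of Math.} 112 (1980).

\bibitem[HZ87]{HZ} R. Hain, S. Zucker. Unipotent variations of mixed Hodge structure. \emph{Invent. Math.} 88 (1987).

\bibitem[Jou73]{Jou} J.-P. Jouanolou. Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique. In \emph{Algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Kle74]{Kle} S. Kleiman. The transversality of a general translate. \emph{Compositio Math.} 28 (1974).

\bibitem[McD89]{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in combinatorics}, Cambridge University Press, 1989.

\bibitem[Mor78]{Morg} J. Morgan. The algebraic topology of smooth algebraic varieties. \emph{Publ. Math. IH\'ES} 48 (1978).

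\bibitem[Nor83]{Nori} M. Nori. Zariski's conjecture and related problems. \emph{Ann. Sci. \'Ecole Norm. Sup.} 16 (1983).

\bibitem[Ope26]{OAI} OpenAI. Hilbert's tenth problem over the rational numbers. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[PR26]{PR} S. Polevoy, V. Rogov. An affine surface with $3$-step nilpotent fundamental group. arXiv:2611.27475.

\bibitem[Rog25]{Rog25} V. Rogov. o-minimal geometry of higher Albanese manifolds. arXiv preprint, May 2025.

\bibitem[Rog26]{Rog26} V. Rogov. Topology of higher Albanese maps and aspherical varieties with nilpotent fundamental group. arXiv:2607.19013.

\bibitem[Rom77]{Rom} V. A. Roman'kov. Unsolvability of the endomorphic reducibility problem in free nilpotent groups and in free rings. \emph{Algebra and Logic} 16 (1977).

\bibitem[Shi03]{Shim} I. Shimada. Fundamental groups of algebraic fiber spaces. \emph{Comment. Math. Helv.} 78 (2003).

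\bibitem[Shi25]{Shi25} T. Shimoji. On the torsion-free nilpotent fundamental groups of smooth quasi-projective varieties of rank up to seven. arXiv:2510.09026.

\bibitem[Shi26]{Shi26} T. Shimoji. Mixed Hodge structures on the strictly upper triangular Lie algebras. arXiv:2610.23505.

\bibitem[Smo91]{Smo} C. Smory\'nski. \emph{Logical number theory I.} Springer, 1991.

\bibitem[SV86]{SVdV} A. J. Sommese, A. Van de Ven. Homotopy groups of pullbacks of varieties. \emph{Nagoya Math. J.} 102 (1986).

\bibitem[Sun26]{Sun} Z.-W. Sun. 27 unknowns for Hilbert's tenth problem over the rationals. arXiv:2610.20691.

\end{thebibliography}

\end{document}
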